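\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\U}{\mathbb U}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\SLE}{\mathrm{SLE}}\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{\bf A polynomial rate of convergence of random-cluster explorations to $\SLE_\kappa(\kappa-6)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
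We prove that the chordal exploration path of the critical random-cluster model on $\Z^2$ is polynomially close to $\SLE_\kappa(\kappa-6)$, for every cluster weight $q\in[1,4)$. The bound is uniform over all simply connected domains and all positions of the force point. We also prove that the parafermionic observable converges, with a polynomial error. The proof turns a qualitative statement into a quantitative one. It has three main inputs:
\begin{itemize}
\item[a)] convergence, without a rate, of the Dobrushin interface in Jordan domains;
\item[b)] the strong RSW theorem;
\item[c)] the local linear relation satisfied by the parafermionic observable.
\end{itemize}
For the FK-Ising model, a) is a published theorem. For $q\ne2$ we take it from a recent preprint of OpenAI.
\end{abstract}

\section{Introduction}

The critical random-cluster model on a finite subgraph of $\Z^2$ gives to a set $\omega$ of open edges a probability proportional to $\sqrt q^{\,|\omega|}q^{k(\omega)}$, where $k(\omega)$ is the number of clusters. For $q=1$ this is bond percolation, and for $q=2$ it is the FK-Ising model. Throughout the paper we fix $q\in[1,4)$ and set
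\[
\kappa=\frac{4\pi}{\arccos(-\sqrt q/2)}\in(4,6],\qquad \sigma=\frac8\kappa-1\in[\tfrac13,1).
\]

For $q=2$, the Dobrushin interface converges to $\SLE_{16/3}$ \cite{Smi10,CDHKS}. The exploration path, which goes on along the wired arc by passing from loop to loop, converges to $\SLE_{16/3}(16/3-6)$. This was shown by Kemppainen and Smirnov \cite{KS19}, and deduced from the Dobrushin case by Benoist and Hongler \cite{BH} and by Garban and Wu \cite{GW}. For all $q\in[1,4)$, the preprint \cite{O1} proves convergence of Dobrushin interfaces in Jordan domains with uniformly converging boundaries, and of the loops in the plane; see \cite{ADHLM,O3} for $q=4$. None of these theorems gives a speed of convergence. Our main result gives one, in any domain.

\begin{theorem}\label{thm:main}
There are $\alpha>0$ and $C<\infty$, depending only on $q\in[1,4)$, with the following property. Let $(\Omega;a,b,c)$ be any simply connected discrete domain of mesh $\delta$, free on $\partial_{ab}$ and wired on $\partial_{ba}$, and let $\gamma$ be its exploration path from $a$ to $c$. Let $\phi$ map $(\Omega;a,c)$ conformally onto $(\HH;0,\infty)$, and set $R=\delta^{-1}\dist(\phi^{-1}(i),\partial\Omega)$. Then $\eta=\phi(\gamma)$ can be coupled with an $\SLE_\kappa(\kappa-6)$ curve $\tilde\eta$ with force point $\phi(b)\in[0,\infty]$ so that, with probability at least $1-CR^{-\alpha}$,
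\[
\sup_{t\ge0}d\big(\eta(t),\tilde\eta(t)\big)\le CR^{-\alpha}
\qquad\text{and}\qquad
\sup_{t\le R^\alpha}|W_t-\tilde W_t|\le CR^{-\alpha}.
\]
Here $d$ is the spherical distance, both curves are parametrized by half-plane capacity, and $W,\tilde W$ are their driving functions. The fully wired case ($a$ and $b$ adjacent) and the Dobrushin case ($b=c$) are included.
\end{theorem}

Along a Carath\'eodory-convergent sequence of domains we have $R\asymp\delta^{-1}$. The theorem thus extends \cite[Theorem 1.1]{GW} from $q=2$ to $q\in[1,4)$, with an error $O(\delta^\alpha)$.

Polynomial rates were known for loop-erased random walk \cite{BJK,V} and for site percolation on the triangular lattice \cite{BR}. Binder and Richards \cite{BR} derive such a rate for $\SLE_\kappa$ from a rate for a martingale observable. They announce an application, with Chelkak, to the FK-Ising interface. The preprint \cite{O2} obtains power-law errors for certain six-vertex correlations, and uses them to prove convergence of the length measure of the interface. To our knowledge, no rate was known for the exploration path for any $q$, nor for the Dobrushin interface for any $q\neq2$, including bond percolation on $\Z^2$.

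The missing ingredient for $q\ne2$ was an observable with a controlled error. Let $F_\sigma(D,v)$ be Smirnov's parafermionic observable of a Dobrushin domain $(D;a,b)$, summed over the four medial edges around a vertex $v$; see \eqref{eq:Fs}. Let $\Phi$ map $(D;a,b)$ conformally onto $(\R\times(0,\pi);-\infty,+\infty)$. The next theorem is a quantitative form of a conjecture of Smirnov \cite{Smi06}.

\begin{theorem}\label{thm:para}
There are $A\in\R\setminus\{0\}$, $\alpha>0$ and $C<\infty$, depending only on $q\in[1,4)$, such that for every Dobrushin domain $D$ of unit mesh and every vertex $v$,
\[
\big|F_\sigma(D,v)-A\,\Phi'(v)^\sigma\big|\le C\dist(v,\partial D)^{-\sigma-\alpha}.
\]
\end{theorem}

The proof has four steps.
\begin{enumerate}
\item First, we show that boundary conditions are forgotten along a strip at the speed dictated by conformal invariance (Section~\ref{sec:stab}). This removes the Jordan assumption from \cite{O1}. It also shows that two-arm observables depend on the domain in a H\"older way.
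\item Second, we study a companion observable $F_{\sigma-2}$ of spin $\sigma-2$. The local relation reads $\bar\partial F_\sigma+\partial F_{\sigma-2}\approx0$, so $F_{\sigma-2}$ measures the failure of holomorphicity. We prove that it is smaller than the natural size of $F_\sigma$ by a \emph{power} of the scale (Section~\ref{sec:decay}). Otherwise a blow-up would give a nonzero $\SLE$ martingale of slow growth, and a Liouville theorem excludes this. Only qualitative convergence is needed here.
\item Third, we solve the resulting boundary value problem in polygons, and transfer the answer to all domains by the first step (Section~\ref{sec:para}).
\item Finally, we split the exploration path into excursions and dust, as in \cite{BH,GW}, and treat both quantitatively (Section~\ref{sec:main}).
\end{enumerate}
The blow-up follows the compactness method of Avellaneda and Lin \cite{AL}. Bounding a monotone density by a screening crossing is a known device; see for instance the collar lemma of \cite{O1}. The passage from an observable to the driving function and then to the curve follows the scheme of \cite{LSW,BJK,V,BR}.

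\section{Preliminaries}

Constants $c,C>0$ depend only on $q$ and on the exponents fixed in each statement. We use FKG, comparison of boundary conditions, the domain Markov property and duality freely. For the Koebe and Beurling estimates we refer to \cite{Pom}.

\subsection{Dobrushin domains and exploration paths}

Rotate and scale the lattice so that the primal and dual vertices together form $\Z^2$. The diagonals of each unit square, or \emph{tile}, are a primal edge and its dual. Draw in the tile the two quarter-circles that avoid the open diagonal. They join midpoints of sides, which we call \emph{ports}, and form \emph{strands}. We orient strands with the primal vertices on their left.

A discrete domain is a bounded simply connected domain whose boundary consists of sides of tiles. Slits are allowed. In a \emph{Dobrushin domain} $(D;a,b)$, an incoming boundary port $a$ and an outgoing one $b$ are marked. The other boundary ports are joined in pairs by \emph{caps}, which turn around the primal vertices of the free arc $\partial_{ab}$ and around the dual vertices of the wired arc $\partial_{ba}$. A configuration has weight $\sqrt q^{\,\#\text{loops}}$. The \emph{interface} is the strand from $a$ to $b$.

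Let $c$ be an outgoing port of the wired arc, or $c=b$. Keep the sampled configuration, but put free caps on $\partial_{bc}$. The strand from $a$ now ends at $c$: this is the \emph{exploration path}. It follows the interface until it hits $\partial_{bc}$. There it \emph{restarts}: the unexplored domain in front of $c$ is a Dobrushin domain with two adjacent marked ports, the path follows its interface, and so on. We write $b_t$ for the second marked point at time $t$.

We make the usual identifications. Paths are drawn as simple curves inside the domain. A slit domain differs from the Dobrushin domain of unexplored tiles only behind crosscuts of length $O(1)$. By Beurling's estimate, this changes the conformal data at a point at distance $R$ from the boundary by $O(R^{-1/3})$, which is absorbed in our error terms. Crosscuts defined in conformal coordinates are replaced by nearby lattice paths.

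Fix a primal vertex $v\in D$. Let $r(D)=\dist(v,\partial D)$, and let $\phi_D:D\to\U$ be the conformal map onto the unit disc with $\phi_D(v)=0$ and $\phi_D'(v)>0$. A \emph{framing} is a real lift $\vartheta(b)$ of the direction of the interface $\gamma$ at $b$. It extends continuously to a lift $\vartheta(e)$ of the direction at each port $e\in\gamma$. For $s\in\R$, set
\begin{equation}\label{eq:Fs}
O_s=\sum_{e\sim v}\one_{\{e\in\gamma\}}e^{-is\vartheta(e)},\qquad F_s(D)=F_s(D,v)=\E[O_s],
\end{equation}
where the sum is over the four ports next to $v$. The framing also fixes the branch of $\Phi'^{\sigma}$: we require that $\arg\Phi'=-\vartheta$ wherever $\gamma$ runs along the boundary.

Let $\sbb=\vartheta(b)+\arg\phi_D'(b)$, so that $\phi_D(b)=e^{i\sbb}$. Define $\sa\in(\sbb-2\pi,\sbb)$ by $\phi_D(a)=e^{i\sa}$, and put
\[
\Theta=\sbb-\sa,\qquad S=\sin(\Theta/2).
\]
A framed continuum domain is a simply connected domain with a base point and such a pair $(\sa,\sbb)$. The pair varies continuously when the interface is explored from $a$. Two framed domains, translated to have the same base point, are \emph{$y$-close} if their angles differ by at most $y$, and $\phi_{D'}\circ\phi_D^{-1}$ is defined on $(1-y)\U$ and moves points there by at most $y$. Letting $y\to0$ gives Carath\'eodory convergence.

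\subsection{Crossing estimates and convergence of curves}

\begin{theorem}[RSW; \cite{CDH} for $q=2$, {\cite[Theorem 1.2]{DMT}} in general]\label{thm:rsw}
For each $L$ there is $c(L)>0$ such that two opposite sides of a quad at extremal distance at most $L$ are joined by an open path with probability at least $c(L)$, for any boundary condition. The same holds for dual paths.
\end{theorem}

\begin{theorem}[\cite{CDHKS} for $q=2$, {\cite[Theorem 1.1(i)]{O1}} in general]\label{thm:jordan}
Let $(D;a,b)$ be a bounded Jordan domain with two distinct marked points. Let $D_n$ be simple lattice polygons, of mesh tending to $0$, whose marked boundaries converge uniformly as parametrized curves to that of $D$. Then the Dobrushin interfaces converge in law to chordal $\SLE_\kappa$, for the uniform distance modulo reparametrization.
\end{theorem}

A quad in a slit domain is \emph{avoidable} if two opposite sides of it lie on the boundary and it does not separate the tip from the target. A crossing between these two sides keeps the path out of it: an open one if the quad is to the left of the tip, a dual one if it is to the right. By RSW, interfaces and exploration paths therefore satisfy Condition C2 of \cite{KS17}: after any stopping time, an avoidable quad of extremal length $\ell$ is crossed with probability at most $Ce^{-c\ell}$.

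By \cite{KS17}, this has three consequences in conformal coordinates. The curves and their driving functions are tight. If one of the two converges, so does the other. With probability at least $1-C\rho$, a bounded part of the curve splits into at most $\rho^{-C}$ arcs of diameter $\rho$. The next lemma is a polynomial version of an estimate of \cite{KS17}; see also \cite{BR}.

\begin{lemma}\label{lem:tip}
Let $\eta$ be a simple curve in $(\HH;0,\infty)$ satisfying Condition C2. With probability at least $1-Cr^c$, the following holds at all times $t$ before $\eta$ leaves $\U$. Every crosscut of $\HH\setminus\eta[0,t]$ in $2\U$ that has diameter at most $r$ and separates $\eta(t)$ from $\infty$ is within distance $r^c$ of $\eta(t)$.
\end{lemma}

\begin{proof}
Cut $\eta$ at the successive times when it has moved by $\rho/20$, and cut $[-2,2]$ into intervals of that size. Consider a side of a piece $i$, and a piece $j$ of $\eta$ that is not earlier than $i$. Stop at the first time in $j$ when the tip is joined to this side of $i$ by a crosscut of diameter at most $r$. The probability that $\eta$ later goes a distance $\rho/2$ into the pocket behind this crosscut is at most $C(r/\rho)^c$. Later crosscuts with the same data add to the pocket only points within $\rho/2$ of the first one.

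Now take a crosscut as in the statement. If both its ends are real, there is nothing to prove. Otherwise its later end is some $\eta(s)$, and $\eta(s,t]$ lies in the pocket behind it. A union bound over $\rho^{-C}$ pairs of pieces, with $\rho$ a small power of $r$, finishes the proof.
\end{proof}

\subsection{Facts about $\SLE$}

Chordal $\SLE_\kappa(\kappa-6)$ with force point $x$ is driven by the solution of
\begin{equation}\label{eq:sde}
dW_t=\sqrt\kappa\,dB_t+\frac{6-\kappa}{\theta_t}\,dt,\qquad dV_t=\frac{2}{\theta_t}\,dt,\qquad \theta=V-W,\qquad (W_0,V_0)=(0,x).
\end{equation}
When $x=\infty$ we read $1/\theta=0$ and $V_t-V_0=0$.

Chordal $\SLE_\kappa$ hits a half-disc of radius $r$ around a fixed unmarked boundary point with probability $\asymp r^\sigma$ \cite{AK}. It hits a disc of radius $r$ around an interior point with probability $O(r^{x_2})$ \cite{LR}, where
\[
x_2=1-\kappa/8=\kappa\sigma/8.
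\]

Run chordal $\SLE_\kappa$ in a framed domain, parametrized so that the conformal radius at the base point is multiplied by $e^{-t}$. Let $\tau$ be the time at which the base point is disconnected from $b$. Until time $\tau$, the pair $(\sa_t,\sbb_t)$ drives a radial $\SLE_\kappa(\kappa-6)$, so its law depends only on $(\sa_0,\sbb_0)$ \cite{SW}. The process $e^{x_2t}S_t^\sigma\one_{\{t<\tau\}}$ is a martingale. Let $\PP^*$ be the law tilted by it, and $m=(\sa+\sbb)/2$. By Girsanov's theorem, under $\PP^*$,
\begin{equation}\label{eq:radial}
dm_t=\tfrac12\sqrt\kappa\,dB_t,\qquad d\Theta_t=-\sqrt\kappa\,dB_t+2\cot(\Theta_t/2)\,dt.
\end{equation}
For $t\ge1$, the density of $\Theta_t$ is at most $C\sin^{1+\sigma}(\Theta/2)$, whatever $\Theta_0$ is (see \cite{LR,Zhan}). Hence
\begin{equation}\label{eq:moment}
\E^*[S_t^{-1-\sigma}]\le C\qquad(t\ge1).
\end{equation}

\section{Stability of boundary conditions}\label{sec:stab}

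\subsection{Strips}

A \emph{strip} $Q$ is a quad cut from a Dobrushin domain by two crosscuts, its left and right \emph{ends}, such that each of its two other sides lies in the free arc or in the wired arc. We identify $Q$ conformally with $(0,\ell)\times(0,\pi)$ and call $\ell$ its length. We set $h=2$ if the two sides are of the same type, and $h=1$ otherwise.

Impose a boundary condition $\xi$ on the left end, and keep the part of the domain to the right of $Q$. Let $\varpi$ be the partition of the right end induced by $\xi$ and the configuration in $Q$. Given $\varpi$, the law of the rest does not depend on $\xi$. Let $d(Q)$ be the largest total variation distance between the laws of $\varpi$ for two choices of $\xi$, the maximum being also over the part to the right. By the Markov property, $d(Q)\le\prod_i d(Q_i)$ whenever $Q$ contains disjoint consecutive strips $Q_i$.

By duality we may always assume that the lower side is free. By the triangle inequality it suffices to compare $\xi$ with the free condition, which we denote by $0$. The fully wired condition is denoted by $1$.

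\begin{lemma}\label{lem:crude}
For every strip, $d(Q)\le Ce^{-c\ell}$.
\end{lemma}

\begin{proof}
Couple the two configurations monotonically, revealing edges from the left until the leftmost dual crossing between the two sides is found in the larger one. By RSW it exists with probability at least $1-Ce^{-c\ell}$. It is dual-open in both configurations, so they can be taken equal beyond it.
\end{proof}

Call a sequence of strips \emph{regular} if their lengths converge to some $\ell$ and, in each part $(x,x')\times(0,\pi)$ with any two corners marked, the interface converges to $\SLE_\kappa$. By Theorem~\ref{thm:jordan}, polygonal approximations of a fixed Jordan quad are regular.

\begin{lemma}\label{lem:block}
For a regular sequence of strips, $\limsup_n d(Q_n)\le Ce^{-h\ell}$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Steps 1--3 deal with $q>1$.

\emph{Step 1: a cross-ratio.} Let $Z(\xi,\rho)$ be the partition function of $Q$ with conditions $\xi$ and $\rho$ on the two ends. If $\xi\le\xi'$, then $Z(\xi',\rho)/Z(\xi,\rho)$ is the expectation of an increasing function, so it increases with $\rho$. The same holds with the ends exchanged. Therefore, for all $\xi,\rho,\rho'$,
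\begin{equation}\label{eq:X}
\frac{Z(\xi,\rho')Z(0,\rho)}{Z(\xi,\rho)Z(0,\rho')}\le X:=\frac{Z(1,1)Z(0,0)}{Z(1,0)Z(0,1)}.
\end{equation}

\emph{Step 2: $\limsup_n(X-1)\le Ce^{-h\ell}$.} We compare two Dobrushin measures $\PP^-\le\PP^+$, both with wired right end.
\begin{itemize}
\item If $h=1$, the left end is free under $\PP^-$ and wired under $\PP^+$.
\item If $h=2$, the left end is free under both, but $\PP^-$ lives on the shorter strip $(1,\ell)\times(0,\pi)$.
\end{itemize}
The density $g=d\PP^+/d\PP^-$ on the common edges is increasing. Let $\E^{-,0}$ denote $\E^-$ with the right end made free, and put $X'=\E^-[g]/\E^{-,0}[g]$.

If $h=1$, then $X'=X$. If $h=2$, we claim that $X'-1\ge c(X-1)$. Let $g'$ be the increasing weight that wires the right end, so that $X'=\E^{+,0}[g']/\E^{-,0}[g']$. With probability at least $c$, the two sides are joined by an open path in $(0,1)\times(0,\pi)$. Given the leftmost one, the expectation of $g'$ is at least its value for $Q$ with wired left end, which is $X\E^{+,0}[g']\ge X\E^{-,0}[g']$. If there is no such path, it is at least $\E^{-,0}[g']$. This proves the claim.

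Follow the interface from the lower right corner until it touches the upper side. Let $M$ be the largest distance from the right end that it has reached. On $\{M\le t\}$, with $t\in[1,2]$, we have found a dual crossing, and the law to its left is dominated by $\PP^{-,0}$. Hence
\[
\frac{\PP^+(M\le t)}{\PP^-(M\le t)}=\frac{\E^-[g\mid M\le t]}{\E^-[g]}\le\frac1{X'}.
\]
By RSW, $\PP^-(M\le1)\ge c$. Thus
\begin{equation}\label{eq:test}
1-1/X'\le C\int_1^2\big(\PP^-(M\le t)-\PP^+(M\le t)\big)\,dt.
\end{equation}
The variable $M$ converges in law, because the interface converges and, by RSW, touches the upper side soon after coming close to it.

The two limiting Dobrushin domains are related by a conformal map that fixes the right corners and is within $Ce^{-h\ell}$ of the identity on $[\ell-3,\ell]\times[0,\pi]$. To see this, use the coordinate $w=\cosh(\ell-z)$. The strips become half-ellipses of size $\asymp e^\ell$, and the right corners become $\pm1$. Each half-ellipse is mapped onto the half-plane by an odd map $w+O(e^{-2\ell}w^3)$, which settles $h=2$. For $h=1$ we use in addition a M\"obius map that fixes $\pm1$ and exchanges the two left corners; it is $w+O(e^{-\ell})$ on bounded sets. By conformal invariance, the limit of the integral in \eqref{eq:test} is $O(e^{-h\ell})$.

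\emph{Step 3: the partition.} Let $Q'$ be the last $K$ units of length of $Q$, and let $N$ be the number of clusters of $Q'$ that cross it lengthwise. A wired side counts as one of them. Exploring these clusters from top to bottom, RSW shows that each new one costs a factor $Ce^{-cK}$. Fix $K$ so that $\E[q^{2N}]\le C$.

From now on, $X$ is the cross-ratio of $Q\setminus Q'$. By \eqref{eq:X}, the laws under $\xi$ and $0$ of the configuration in $Q'$ and beyond have relative density in $[1/X,X]$. Fix this configuration. Then $\varpi$ is determined by the partition $\lambda$ of the $N$ crossing clusters that is induced from the left.

Let $\mu^\xi$ be the conditional law of $\lambda$ when the right end of $Q$ is free. Wiring that end multiplies weights by $q^{1-|\lambda|}$, so \eqref{eq:X} gives $\mu^\xi[q^{-|\lambda|}]\le X\mu^0[q^{-|\lambda|}]$. In a monotone coupling of $\mu^0$ and $\mu^\xi$, the function $q^{-|\lambda|}$ increases by at least $(q-1)q^{-N}$ whenever the two partitions differ. So $\mu^0$ and $\mu^\xi$ are at total variation distance at most $q^N(X-1)/(q-1)$. The true conditional laws are obtained by reweighting both by one function with values in $[q^{-N},1]$. Their distance is therefore at most $2q^{2N}(X-1)/(q-1)$. Averaging gives $d(Q)\le C(X-1)$.

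\emph{Step 4: $q=1$.} Here $\xi$ affects $\varpi$ only if $Q$ has $h+1$ lengthwise crossings of alternating types, the lowest being open. This is the event that the interface, with the left end wired, traverses $Q$ at least $h+2$ times. By regularity, its probability is asymptotically at most that of the same event in a flat half-annulus of length $\ell-1$. That is $O(e^{-h\ell})$, by the universal two- and three-arm estimates in the half-plane \cite{DMT}.
\end{proof}

\subsection{From Jordan domains to arbitrary domains}

\begin{proposition}\label{prop:uniform}
Let $D_n$ be any Dobrushin domains with $r(D_n)\to\infty$ and $(\sa_n,\sbb_n)\to(\sa,\sbb)$, where $0<\Theta<2\pi$. Then the image of the interface under $\phi_{D_n}$ converges to chordal $\SLE_\kappa$ in $(\U;e^{i\sa},e^{i\sbb})$.
\end{proposition}

\begin{proof}
Let $H(D)$ be the probability that $v$ lies on the wired side of the interface. Let $H_\infty(\Theta)$ be its $\SLE$ counterpart, given by Schramm's formula \cite{Sch}. It is enough to show that $H(D_n)\to H_\infty(\Theta)$ for all sequences as above. Indeed, $H$ is a martingale along the interface, and slit domains are again Dobrushin domains. So $H_\infty$ is a martingale for every subsequential limit. Expanding it at far points, as in \cite{CDHKS}, shows that $W_t$ and $W_t^2-\kappa t$ are local martingales, and L\'evy's theorem applies.

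By duality it suffices to prove that $\limsup H(D_n)\le H_\infty(\Theta)$. Note that $H$ increases if the wired arc is moved inwards. It also increases if the domain is extended across the free arc, even when the extension lies on a separate sheet. By Lemma~\ref{lem:crude}, a modification within conformal distance $y$ of a boundary point changes $H$ by $O(y^c)$, with a constant depending on $\Theta$.

\emph{Step 1: continuous boundaries.} Rescale so that $r(D_n)=1$. Let $f_n=\phi_{D_n}^{-1}$, and let $p_n$ be a boundary point nearest to $v$. By Koebe's theorem, the univalent function $\log(f_n-p_n)$ maps $(1-2^{-k-1})\U$ onto a set of area $O(k)$. Fix $\beta=c/4$. At most $Ck2^{2\beta k}$ dyadic Whitney squares of generation $k$ then have an image of diameter larger than $2^{-\beta k}$.

For each such square with $k\ge k_0$, remove from $D_n$ the $f_n$-image of its Carleson box. We ignore squares whose $f_n$-image is much smaller than a tile, since the same is then true of their boxes. This changes $H$ by $O(\sum_{k\ge k_0}k2^{(2\beta-c)k})$. Both this change and the change in $\Theta$ are small when $k_0$ is large. What remains of $\U$ is a John domain with uniform constants, on which $\log(f_n-p_n)$ is uniformly H\"older, up to errors of the order of the mesh. So the Riemann maps of the reduced domains are asymptotically equicontinuous. We may thus assume that $f_n\to f$ uniformly on $\overline\U$. Let $D=f(\U)$.

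\emph{Step 2: filling the pieces.} The domain $D$ may have slits that are free on both banks, so it cannot be enlarged within the plane. Choose a fine net of points $x_j\in\partial\U$ containing $e^{i\sa}$ and $e^{i\sbb}$. Let $\alpha_j$ be the image of the hyperbolic geodesic from $x_j$ to $x_{j+1}$, and $P_j$ the piece of $D$ behind $\alpha_j$. The pieces have small diameter. Discard those along the wired arc, which increases $H$. Remove tiny conformal neighbourhoods of the points $x_j$, at an arbitrarily small cost. The crosscuts $\alpha_j$ and the central part $D_0$ are now relatively compact in $D$.

Let $K_j$ be the complement of the unbounded component of $\C\setminus\overline{P_j}$. Let $P_j^*$ be the component of the interior of $K_j$ that contains $P_j$. The set $D\setminus\overline{P_j}$ is connected and not small, so it lies outside $K_j$. Hence $P_j^*$ meets neither $D_0$ nor $\overline{P_k}$ for $k\ne j$. Being connected and containing $P_j$, it lies outside $K_k$. The sets $P_j^*$ are therefore disjoint, and attaching them to $D_0$ gives a simply connected planar domain $D^*$. As the net gets finer and the removed neighbourhoods shrink, $D^*$ tends to $D$ in the Carath\'eodory sense, together with the marked points.

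\emph{Step 3: one piece at a time.} Choose piecewise smooth Jordan domains $P_j^+$ that coincide with $P_j$ near $\alpha_j$ and contain a small neighbourhood of the rest of $K_j$. As these neighbourhoods shrink, $P_j^+\to P_j^*$ by the kernel theorem. Fix $y>0$. Let $P_j^-$ be $P_j^+$ minus its boundary layer of conformal thickness $y$, where we remove nothing in a fixed smaller neighbourhood of $\alpha_j$. If $P_j^+$ is close enough to $P_j^*$, then $\overline{P_j^-}\subset P_j^*$ away from $\alpha_j$.

Let $E^\pm$ be obtained by gluing the $P_j^\pm$ to $D_0$ along the $\alpha_j$, each on its own sheet. Let $E_n^\pm$ be their polygonal approximations. For large $n$ we have $H(D_n)\le H(E_n^+)$, up to the costs above. The domain $E^-$ is a planar Jordan domain.

Pass from $E^+$ to $E^-$ by removing each layer in $O(1/y)$ portions of conformal diameter $O(y)$. The half-annuli around each portion lie in a single $P_j^+$, and they are fixed Jordan quads with free sides. Cut them into blocks of a large fixed length and apply Lemma~\ref{lem:block} with $h=2$. In the limit $n\to\infty$, each portion changes $H$ by $O(y^{3/2})$. Hence, by Theorem~\ref{thm:jordan},
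\[
\limsup_n H(E_n^+)\le H_\infty(\Theta(E^-))+O(y^{1/2}).
\]
Let $P_j^+\to P_j^*$, then $y\to0$, and then refine the net.
\end{proof}

Thus every sequence of strips with converging lengths is regular, provided that their inradii at the conformal centre tend to infinity. Lemma~\ref{lem:block} therefore holds uniformly: for each $\ell_0$ there is $r_0$ such that
\begin{equation}\label{eq:block}
d(Q)\le Ce^{-h\ell_0}
\end{equation}
for all strips of length $\ell_0+O(1)$ whose inradius at the centre is at least $r_0$. The constant $C$ does not depend on $\ell_0$.

\subsection{H\"older continuity of two-arm observables}

Let $U_s(R)$ be the supremum of $|\E[O_s\mid\text{configuration outside }B(v,R)]|$ over all Dobrushin domains containing $B(v,R)$ and all outside configurations. It is non-increasing in $R$ and at most $4$.

\begin{proposition}\label{prop:holder}
Fix $\nu<1$. Let $r(D)=R$, and let $D'$ be $y$-close to $D$, with $R^{-1/3}\le y\le1/10$. Then
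\[
|F_s(D)-F_s(D')|\le C(y/S)^\nu\,U_s(R/10),\qquad |F_s(D)|\le CS^c\,U_s(R/10).
\]
\end{proposition}

\begin{proof}
By Condition C2, the interface reaches $B(v,R/10)$ with probability at most $CS^c$. Stopping it at that time gives the second bound.

For the first bound we may assume that $y\le cS$. Let $E$ be the discretization of $\phi_D^{-1}((1-2y)\U)$, marked at the angles $\sa$ and $\sbb$. It is obtained from $D$, and also from $D'$, by removing a layer of conformal thickness $O(y)$ and moving the marked points by $O(y)$. It inherits the same framing from both. Carry out either change in $O(1/y)$ steps, each within conformal distance $O(y)$ of one boundary point.

Consider a step at distance $\asymp ky$ from the nearest marked point, $k\ge1$. The half-annuli around it are strips with $h=2$ at radii from $Cy$ to $c\min(ky,S)$. They are strips with $h=1$ at radii from $Cky$ to $cS$. By Koebe's theorem, their inradii are at least of order $y^2R\ge R^{1/3}$. Apply \eqref{eq:block} with $\ell_0$ large. For any fixed $\epsilon>0$, the laws of the partition on the outermost half-circle, before and after the step, are at total variation distance at most
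\[
Ck^{-2+\epsilon}(ky/S)^{1-\epsilon}\quad\text{if }ky\le S,\qquad C(y/S)^{2-\epsilon}\quad\text{otherwise.}
\]
In the second case, when $S$ is small, we also use the half-annuli at radii from $CS$ to $cky$. They contain no marked point, and improve the bound to $Ck^{-2+\epsilon}$.

At most one marked point lies inside the half-circle. So the partition determines how the strands are linked inside it. The winding of a simple arc inside it is determined by the endpoints. Hence the conditional expectation of $O_s$ given the partition is the same function before and after the step. This function is bounded by $U_s(R/10)$. Summing over $k$ gives $C(y/S)^{1-2\epsilon}U_s(R/10)$.
\end{proof}

\section{Decay of twisted two-arm observables}\label{sec:decay}

The goal of this section is the following estimate. Put
\[
\Delta_s=x_2+\min\Big\{\frac\sigma2,\ \min_{\lambda\in s+4\Z}\frac{\kappa\lambda^2}8\Big\}.
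\]

\begin{proposition}\label{prop:decay}
For every $\beta\in(0,\Delta_s)$, we have $U_s(R)\le CR^{-\beta}$.
\end{proposition}

We will use it for two spins. Since $\kappa>4$,
\begin{equation}\label{eq:gap}
\Delta_\sigma=\sigma,\qquad \Delta_{\sigma-2}=\sigma+\frac{\sigma(\kappa-4)}8>\sigma .
\end{equation}

\subsection{Four strands}

Fix a configuration outside $B(v,R)$. Follow all strands from the boundary of this disc until they leave it or reach $B(v,Re^{-j})$. An even number of them reach the smaller disc. If exactly two do, the unexplored tiles around $v$ form a Dobrushin domain. Its interface is a piece either of $\gamma$ or of a loop, and we know which.

Let $p_j$ (resp.\ $p_j'$) be the $\limsup$, as $R\to\infty$, of the largest conditional probability that at least two (resp.\ four) strands reach $B(v,Re^{-j})$. Set $p_0=p_0'=1$.

\begin{lemma}\label{lem:four}
We have $p'_j\le Ce^{-(x_2+\sigma/2)j}$.
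\end{lemma}

\begin{proof}
Four strands require two distinct open clusters of the annulus that cross it. Reveal the clusters attached to the outer circle one by one, until a crossing one is found. A second one can exist only if the complement of the first still has a crossing component. This event forces two crossing strands.

That component is a strip with free sides, of length $\ell\ge j/2-O(1)$. By monotonicity, and by RSW in its first unit of length, the conditional probability of an open crossing is at most a constant times the probability that the interface travels a length $\ell-1$ when one end is wired and the other is free. If $\ell$ is large in terms of $j$, RSW bounds this by $e^{-\sigma j/2}$. Otherwise, Beurling's estimate shows that the inradius of the strip tends to infinity with $R$. Proposition~\ref{prop:uniform} and the $\SLE$ boundary estimate then give the bound $Ce^{-\sigma j/2}+o(1)$. Thus $p'_j\le Ce^{-\sigma j/2}p_j$.

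Now decompose according to the first $j$ for which fewer than four strands remain. Proposition~\ref{prop:uniform} and the $\SLE$ interior estimate give $p_J\le C\sum_{j=1}^Jp'_{j-1}e^{-x_2(J-j)}$. So $t_j=e^{x_2j}p_j$ satisfies $t_J\le C\sum_{j<J}e^{-\sigma j/2}t_j$. By Gr\"onwall's lemma, it is bounded.
\end{proof}

\subsection{A Liouville theorem}

For a framed continuum domain $D$, write $e^{-t(D)}$ for its conformal radius. Let $e^{i\varphi}D$ be its rotation about the base point, with both angles increased by $\varphi$.

\begin{lemma}\label{lem:liouville}
Let $0<\beta<\Delta_s$ and $\sigma<\nu<1$. Let $u$ be a function on framed continuum domains such that:
\begin{enumerate}
\item[(1)] $u(e^{i\pi/2}D)=e^{-is\pi/2}u(D)$;
\item[(2)] $|u(D)|\le C(1+e^{\beta t(D)})$, and $|u(D)-u(D')|\le C(y/S)^\nu(1+e^{\beta t(D)})$ if $D'$ is $y$-close to $D$ and $y\le1/10$;
\item[(3)] $u(D)=\E[u(D_T);\,T<\tau]$ for all $T$, where $D_T$ is the slit domain of $\SLE_\kappa$.
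\end{enumerate}
Then $u=0$.
\end{lemma}

\begin{proof}
For $\lambda\in s+4\Z$, the Fourier mode $\int_0^{\pi/2}e^{i\lambda\varphi}u(e^{i\varphi}D)\,d\varphi$ satisfies the same assumptions. So we may assume that $u(e^{i\varphi}D)=e^{-i\lambda\varphi}u(D)$ for all $\varphi$.

\emph{The shape of $D$ does not matter.} Let $D'$ be the disc with the same conformal radius $e^{-t}$ and the same angles as $D$. Place the base point at $0$, and let $f=e^t\phi_D^{-1}$, so that $f(\zeta)=\zeta+O(\zeta^2)$ for $|\zeta|\le1/2$. Drive $\SLE$ in $D$ and $D'$ by the same pair $(\sa_\cdot,\sbb_\cdot)$. Let $G:\U\to\U$ be the inverse of the radial Loewner map at time $T$. Then
\[
\phi_{D'_T}\circ\phi_{D_T}^{-1}=G^{-1}\circ f\circ G.
\]
For $|z|\le1-y$, the growth theorem and the distortion theorem for $1/G(1/\cdot)$ give
\[
|G(z)|\le e^{-T}/y^2,\qquad |G(z)|^2/|G'(z)|\le e^{-T}/y.
\]
Take $y=C_1e^{-T/2}$ with $C_1$ large. Then $|f(G(z))-G(z)|$ is a small multiple of $y|G'(z)|$. By Koebe's theorem, $D'_T$ is $y$-close to $D_T$. By (2), (3) and \eqref{eq:moment},
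\[
|u(D)-u(D')|\le C_t\,e^{\beta T}e^{-\nu T/2}\,\E[S_T^{-\nu};T<\tau]\le C_t\,e^{(\beta-x_2-\nu/2)T}.
\]
This tends to $0$ as $T\to\infty$, because $\beta<x_2+\sigma/2$.

\emph{The angle $\Theta$ does not matter.} We can now write $u(D)=e^{-i\lambda m}S^\sigma e^{x_2t}g(t,\Theta)$, and (3) becomes
\begin{equation}\label{eq:g}
g(t,\Theta_0)=\E^*\big[e^{-i\lambda(m_T-m_0)}g(t+T,\Theta_T)\big].
\end{equation}
With $T=1$, assumption (2) and \eqref{eq:moment} give $|g(t,\Theta)|\le Ce^{(\beta-x_2)t}$ for $t\ge0$. Together with the H\"older bound in (2), this gives
\[
|g(t,\Theta)-g(t,\Theta')|\le Ce^{(\beta-x_2)t}\,|\Theta-\Theta'|^\nu S^{-1-\sigma}.
\]
The drift in \eqref{eq:radial} has derivative at most $-1$. So two solutions driven by the same Brownian motion satisfy $|\Theta_T-\Theta'_T|\le2\pi e^{-T}$, and they have the same $m_T-m_0$. By \eqref{eq:g} and \eqref{eq:moment}, $|g(t,\Theta)-g(t,\Theta')|\le C_te^{(\beta-x_2-\nu)T}\to0$.

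Thus $g$ depends on $t$ only, and \eqref{eq:g} reads $g(t)=e^{-\kappa\lambda^2T/8}g(t+T)$. The right-hand side tends to $0$, because $\beta<x_2+\kappa\lambda^2/8$.
\end{proof}

\subsection{Blow-up}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Suppose that $R^\beta U_s(R)$ is unbounded. Choose $R_n\to\infty$ such that
\begin{equation}\label{eq:record}
U_s(R)\le2(R_n/R)^\beta\,U_s(R_n)\qquad\text{for all }R\le R_n.
\end{equation}
Let $u_n(D/R_n)=F_s(D)/U_s(R_n)$. By Proposition~\ref{prop:holder} and the Arzel\`a--Ascoli argument, a subsequence converges to a function $u$ on framed continuum domains, in the sense that $u_n(D_n)\to u(D)$ whenever $D_n\to D$.

The limit satisfies (2) of Lemma~\ref{lem:liouville}. It satisfies (1) because rotation by $\pi/2$ about $v$ preserves the lattice. For (3), recall that $F_s$ is a martingale along the discrete interface. Stop it when the conformal radius has been multiplied by $e^{-T}$, or when $S$ drops to a small level $s_0$. By Proposition~\ref{prop:uniform}, the stopped framed domain converges in law. The functions $u_n$ are bounded on these domains, so the martingale identity passes to the limit. The second stopping rule contributes $O(s_0^c)$ by Proposition~\ref{prop:holder}, and we let $s_0\to0$. Hence $u=0$.

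Let $U^*_s(R)=\sup\{|F_s(D)|:r(D)\ge R\}$. We claim that $U_s^*(R_ne^{-j})=o(U_s(R_n))$ for each fixed $j$. By exploring the interface until it reaches $B(v,R_n)$, we may assume that $r(D)\asymp R_n$. Domains with small $S$ are covered by the second bound of Proposition~\ref{prop:holder}. The others form a precompact family, on which $u_n\to0$ uniformly.

Finally, start from any configuration outside $B(v,R_n)$. Follow the strands until the first $j\le J$ for which fewer than four remain. At that point the conditional expectation of $O_s$ is either $0$ or $F_s$ of a Dobrushin domain. Therefore
\[
U_s(R_n)\le\sum_{j=1}^JU_s^*(R_ne^{-j-1})+(p_J'+o(1))\,U_s(R_ne^{-J-1}).
\]
Divide by $U_s(R_n)$ and let $n\to\infty$. By \eqref{eq:record} and Lemma~\ref{lem:four}, we get $1\le Ce^{(\beta-x_2-\sigma/2)J}$. This is false for large $J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:para}}\label{sec:para}

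\subsection{The boundary value problem in polygons}

Let $J(e)=\E[\one_{\{e\in\gamma\}}e^{i(1-\sigma)\vartheta(e)}]$. Since $\sqrt q=2\cos((1-\sigma)\pi/2)$, the sum of $J$ over the two ports entering a tile equals its sum over the two ports leaving it \cite{Smi06,RC,DST}. Multiply this relation by the value of a smooth function $\psi$ at the centre of the tile, and sum over tiles. Across an inner port $e$, the increment of $\psi$ is $e^{i\vartheta(e)}\partial\psi+e^{-i\vartheta(e)}\bar\partial\psi+O(|\nabla^2\psi|)$. Grouping ports by primal vertices, we obtain
\begin{equation}\label{eq:parts}
\sum_v\big(F_\sigma\,\bar\partial\psi+F_{\sigma-2}\,\partial\psi\big)(v)
=2i\sin\frac{(1-\sigma)\pi}2\sum_{\text{caps}}\pm\,p\,e^{i(1-\sigma)\vartheta}\psi+\mathcal E.
\end{equation}
The last sum is over the caps on straight parts of the boundary, and the sign depends on the arc. For each cap, $p$ is the probability that $\gamma$ uses it, and $\vartheta$ is the direction of $\gamma$ at its midpoint, which is deterministic. As $|J|\le1$, the error $\mathcal E$ is at most a constant times the sum of $|\nabla^2\psi|$ over tiles, of $|\nabla\psi|$ over boundary ports, and of $|\psi|$ over corners and marked points.

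Write $G(D,v)=F_\sigma(D,v)/\Phi'(v)^\sigma$. This ratio does not depend on the framing. Note that $|\Phi'(v)|\asymp S/r(D)$.

\begin{lemma}\label{lem:polygon}
Let $y=R^{-\mathfrak a}$, with $\mathfrak a>0$ small enough. Let $D$ be a Dobrushin domain of diameter at most $R/y^3$, made of square blocks of even side $\asymp y^4R$, and marked at midpoints of sides of blocks. Let $v_0,v_1$ be vertices at distance at least $y^6R$ from $\partial D$. Assume that $S\ge y$ at both, and that their hyperbolic distance is $O(\log(1/y))$. Then
\[
\Im G(D,v_j)=O(y),\qquad G(D,v_0)=G(D,v_1)+O(y).
\]
\end{lemma}

\begin{proof}
Let $\zeta=e^\Phi$, normalized so that $|\zeta(v_0)|=1$, and put $\zeta_j=\zeta(v_j)$. Take bounded $c_0,c_1\in\C$ with $\Re(c_0+c_1)=0$, and set
\[
\psi_0=(\Phi')^{1-\sigma}\,k(\zeta),\qquad k(\zeta)=\zeta\sum_{j=0,1}\Big(\frac{c_j}{\zeta-\zeta_j}+\frac{\bar c_j}{\zeta-\bar\zeta_j}\Big).
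\]
The function $k$ is real on $\R$ and vanishes at $0$ and $\infty$. The function $\psi_0$ is holomorphic in $D$ except for simple poles at the $v_j$, with residues $\mathsf r_j=c_j\Phi'(v_j)^{-\sigma}$. Let $\chi_j$ be a smooth radial cut-off around $v_j$, equal to $1$ near $v_j$ and supported in a disc of radius $y^{20}R$. We use the smooth test function
\[
\psi=\psi_0-\sum_j\chi_j\,\frac{\mathsf r_j}{z-v_j}.
\]

On the boundary, $e^{i\vartheta}\Phi'>0$ and $k$ is real. So the first term on the right of \eqref{eq:parts} is purely imaginary.

Let $\rho(z)$ be the distance from $z$ to the corners and marked points, truncated at the side of a block. By reflection and Beurling's estimate, the derivative of the Riemann map of $D$ centred at $v_0$ is at most $y^{-C}(\rho R)^{-1/2}$. The zeros of $k$ cancel the poles of $\Phi'$ at $a$ and $b$. By Cauchy's estimate,
\[
|\nabla^n\psi|\le y^{-C}\rho^{-n}(\rho R)^{-(1-\sigma)/2},\qquad n=0,1,2.
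\]
There are at most $y^{-C}$ corners, so $|\mathcal E|\le y^{-C}R^{-(1-\sigma)/2}$.

By \eqref{eq:gap}, we can fix $\beta$ with $\sigma<\beta<\min\{\Delta_{\sigma-2},(1+\sigma)/2\}$. Proposition~\ref{prop:decay} gives $|F_{\sigma-2}(v)|\le C\dist(v,\partial D)^{-\beta}$. Since $\beta+(1-\sigma)/2<1$, the singularities at the sides and corners are integrable, and
\[
\sum_v|F_{\sigma-2}\,\partial\psi|\le y^{-C}R^{\sigma-\beta}.
\]
We choose $\mathfrak a$ so small that both error terms are at most $y$.

Near $v_j$, the function $\bar\partial\psi$ is $\mathsf r_j$ times a radial bump of integral $\pi$. It vanishes elsewhere. Moving the base point within this bump gives a framed domain that is $O(y^7)$-close to the original one. By Propositions~\ref{prop:holder} and~\ref{prop:decay}, with $\nu$ close to $1$ and the exponent of $U_\sigma$ close to $\sigma$, we may replace $F_\sigma(v)$ by $F_\sigma(v_j)$ there, at a total cost $O(y)$. Primal vertices have density $1/2$, so the real part of \eqref{eq:parts} reads
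\[
\Re\big(c_0G(D,v_0)+c_1G(D,v_1)\big)=O(y).
\]
Take $(c_0,c_1)=(i,0)$, $(0,i)$ and $(1,-1)$.
\end{proof}

\subsection{General domains and the constant}

Let $D$ be any Dobrushin domain, $R=r(D)$ and $y=R^{-\mathfrak a}$. We use the bound $U_\sigma(R)\le CR^{-\sigma+\epsilon}$ with $\epsilon$ much smaller than $\mathfrak a$. If $S\le y^{1/10}$, both terms in Theorem~\ref{thm:para} are $O(R^{-\sigma-c})$, by Proposition~\ref{prop:holder}. So assume that $S\ge y^{1/10}$.

Approximate $\phi_D^{-1}((1-y)\U)$ by a union $D'$ of blocks of side $L\asymp y^4R$, marked near the angles $\sa$ and $\sbb$. By Koebe's theorem, $D'$ has diameter $O(R/y^2)$, and the curve that we approximate is almost straight at scale $L$. The domain $D'$ is $O(y^{1/2})$-close to $D$. By Proposition~\ref{prop:holder}, $G(D,v)=G(D',v)+O(y^c)$.

Let $v_1$ be a vertex at distance $yL+O(1)$ from the marked point $b$ of $D'$, along the inner normal. Lemma~\ref{lem:polygon} gives $G(D',v)=G(D',v_1)+O(y)$. Seen from $v_1$, the domain $D'$ is $O(y^{1/2})$-close to the single block next to $b$, marked at $b$ and at the opposite midpoint. Up to a rotation by a multiple of $\pi/2$ and lattice rounding, this block and the point $v_1$ depend only on $R$. By Proposition~\ref{prop:holder} again, there is a real number $A_R$, independent of $D$, such that
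\[
G(D,v)=A_R+O(R^{-c}).
\]

Now apply Lemma~\ref{lem:polygon} in a square, at two points whose distances from the boundary are $R$ and $R'\in[R,2R]$. It gives $A_R-A_{R'}=O(R^{-c})$. Hence $A_R=A+O(R^{-c})$ for some $A\in\R$, and the estimate of Theorem~\ref{thm:para} follows.

It remains to show that $A\ne0$. Suppose that $A=0$. Then $|F_\sigma|+|F_{\sigma-2}|\le C\dist(v,\partial D)^{-\sigma-c'}$ for some $c'\in(0,1-\sigma)$. Take a square of side $R$, and let $\psi\ge0$ be a bump of height $1$ and width $R/10$ around the midpoint of a free side. By \eqref{eq:parts}, the sum of $p$ over the caps near that midpoint is $O(R^{1-\sigma-c'})$. We contradict this by showing that $p\ge R^{-\sigma-o(1)}$ for each such cap.

The number $p$ is the probability that the vertex inside the cap is connected to the wired arc. Let $w(r)$ be this probability in a half-box of radius $r$ around the vertex, free on the bottom and wired elsewhere. In the half-box of radius $Kr$, the wired arc is connected to the half-box of radius $r/2$ with probability at least $cK^{-\sigma}$, once $r\ge r_0(K)$. This follows from Theorem~\ref{thm:jordan} and the $\SLE$ boundary estimate. By FKG and RSW we may also require an open half-circuit between radii $r/2$ and $r$. Conditioning on the outermost one gives $w(Kr)\ge cK^{-\sigma}w(r)$, with $c$ independent of $K$. Since $K$ is arbitrary, $w(r)\ge r^{-\sigma-o(1)}$. The same gluing gives $p\ge c\,w(R/10)$. \qed

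\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{General setup}

Let $g_t$ be the Loewner maps of $\eta$. Set $V_t=g_t(\phi(b_t))$ and $\theta=V-W$. We use three parameters:
\[
\eps=R^{-\mathfrak b},\qquad \varrho=\eps^{10},\qquad L\ge1.
\]
The exponent $\mathfrak b>0$ is so small that $R^{-1/3}$ and the factor $R^{-\alpha}$ from Theorem~\ref{thm:para} are at most $\varrho^4$. The number $L$ will be a small power of $1/\eps$. In this section, $\lesssim$ and $O(\cdot)$ hide factors $CL^C$. We stop the path at the first lattice time $\mathfrak t$ at which $t\ge L^2$ or $|W_t|\ge L$. Until then, the hull has diameter at most $CL$.

By Beurling's estimate, one lattice step changes $t$, $W$ and $V$ by $O(R^{-1/3})$. At a restart, $V$ jumps to the right, and $\theta=O(R^{-1/3})$ both before and after the jump. At all other times, $dV=2\,dt/\theta$. Define
\begin{equation}\label{eq:N}
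N=W-\tfrac{6-\kappa}2(V-V_0),\qquad\text{so that}\qquad \theta=\theta_0+\tfrac{\kappa-4}2(V-V_0)-N.
\end{equation}
For the solution of \eqref{eq:sde}, $N=\sqrt\kappa B$. We will show that the discrete process $N$ is close to $\sqrt\kappa B$, and then recover $V$ and $W$ from it.

Cut the path into \emph{stages}, the last of which is stopped at $\mathfrak t$. A stage that starts with $\theta\ge\eps$ is \emph{regular}, and lasts until $\Delta t\ge\varrho^2$ or $|\Delta W|\ge\varrho$. Any other stage is \emph{dust}, and lasts until $\theta\ge2\eps$. We write $\mathcal F$ for the past at the start of a stage.

\subsection{Regular stages and dust}

\begin{lemma}\label{lem:regular}
In a regular stage, $\E[\Delta N\mid\mathcal F]$ and $\E[(\Delta N)^2-\kappa\Delta t\mid\mathcal F]$ are $O(\varrho^2\eps^6)$. The expected number of regular stages is $O(\varrho^{-2})$.
\end{lemma}

\begin{proof}
During the stage $\theta\ge\eps/2$, so there is no restart. Let $v$ be a vertex nearest to $\phi^{-1}(g_t^{-1}(W_t+i))$, where $t$ is the starting time. Let $Z=g(\phi(v))-W$, which stays close to $i$. By Koebe's theorem, the distance from $v$ to the boundary of the slit domain is comparable to $R$, up to factors $CL^C$.

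The observable $F_\sigma$ at $v$ is a martingale during the stage. In the slit domain,
\[
\Phi'(v)^\sigma=\phi'(v)^\sigma M,\qquad M=\Big(\frac{g'(\phi(v))\,\theta}{Z(\theta-Z)}\Big)^\sigma,
\]
and $|M|\gtrsim\eps$. Since $A\ne0$, Theorem~\ref{thm:para} gives $\E[\Delta M/M\mid\mathcal F]=O(\varrho^4/\eps)$.

On the other hand, the Loewner equation and Taylor's formula give
\[
\frac{\Delta M}M=A_1\Big(\Delta W-\frac{6-\kappa}\theta\Delta t\Big)+A_2\big((\Delta W)^2-\kappa\Delta t\big)+O(\varrho^3\eps^{-3}),
\]
\[
A_1=\sigma\Big(\frac1Z-\frac1\theta\Big),\qquad \frac{A_2}{A_1}=\frac12\Big(\frac{1+\sigma}Z+\frac{1-\sigma}\theta\Big).
\]
Here we used $\kappa(1+\sigma)=8$ and $\kappa(1-\sigma)=2(\kappa-4)$. We have $|A_1|\ge c$, $|\Im(A_2/A_1)|\ge c$ and $|A_2/A_1|\le C/\eps$. Divide by $A_1$, and take imaginary and then real parts. Both brackets have conditional expectation $O(\varrho^3\eps^{-4})=O(\varrho^2\eps^6)$. Since $\Delta V=2\Delta t/\theta+O(\varrho^3\eps^{-2})$, the first claim follows.

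Every regular stage except possibly the last satisfies $(\Delta W)^2+\Delta t\ge\varrho^2$. The conditional expectation of this quantity is $(1+\kappa)\E[\Delta t\mid\mathcal F]+O(\varrho^2\eps^6)$. Summing over the stages gives the second claim.
\end{proof}

\begin{lemma}\label{lem:dust}
The sum, over all dust stages, of their durations and of the oscillations of $N$ has expectation $O(\eps^{1-\sigma})$.
\end{lemma}

\begin{proof}
If $b=c$ there is no dust. Otherwise, we first count the dust stages. In a regular stage, \eqref{eq:N}, Lemma~\ref{lem:regular} and Taylor's formula give
\[
\E[\Delta(\theta^\sigma)\mid\mathcal F]=\sigma\theta^{\sigma-2}\Big(\kappa-4-\frac{\kappa(1-\sigma)}2\Big)\E[\Delta t\mid\mathcal F]+O(\varrho^2\eps^4)=O(\varrho^2\eps^4).
\]
Each completed dust stage increases $\theta^\sigma$ by at least $(2^\sigma-1)\eps^\sigma$. An unfinished one decreases it by at most $\eps^\sigma$. The total change of $\theta^\sigma$ is at most $|\theta_{\mathfrak t}-\theta_0|^\sigma\lesssim1$. So the expected number of dust stages is $O(\eps^{-\sigma})$.

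Now map out the past at the start of a dust stage by $g_t-W_t$. When the new curve first reaches height $H$, the harmonic measure of its right side seen from infinity, and hence $\theta$, is at least $cH$. So during the stage the curve stays below height $C_1\eps$.

To get past a real point $\pm jK\eps$, the curve must therefore enter the half-disc of radius $2C_1\eps$ around it. Stop when it first comes within horizontal distance $K\eps/2$ of this point. For a large constant $K$, Condition C2 bounds the conditional probability of entering the half-disc by $1/2$. So the diameter $\mathsf d$ of the new curve has an exponential tail at scale $\eps$. The oscillations of $W$ and $V$ are at most $C(\mathsf d+\eps)$, and the duration is at most $C\mathsf d^2$. Summing over the stages proves the lemma.
\end{proof}

\subsection{The driving function}

Let $\xi_k=\Delta N-\E[\Delta N\mid\mathcal F]$ if stage $k$ is regular, and $\xi_k=0$ otherwise. Then $|\xi_k|\le C\varrho$. We use the Skorokhod embedding as in \cite{LSW}. It gives a Brownian motion $B$ and stopping times $\tau_k$ such that $\sum_{i\le k}\xi_i=\sqrt\kappa B_{\tau_k}$ and
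\[
\kappa\,\E[\Delta\tau\mid\mathcal F]=\E[\xi_k^2\mid\mathcal F],\qquad \E[(\Delta\tau)^2\mid\mathcal F]\le C\varrho^4.
\]
Let $t_k$ be the time at the end of stage $k$. By Lemmas~\ref{lem:regular} and~\ref{lem:dust}, $\tau_k-t_k$ is the sum of a martingale with second moment $O(\varrho^2)$ and a process with expected total variation $O(\eps^{1-\sigma})$. Likewise, $\E\max_k|N_{t_k}-\sqrt\kappa B_{\tau_k}|=O(\eps^{1-\sigma})$. The oscillation of $N$ within a regular stage is $O(\varrho)$. By the inequalities of Doob and Markov and the modulus of continuity of $B$, there is $c\in(0,1)$ such that
\begin{equation}\label{eq:NB}
\sup_{t\le\mathfrak t}|N_t-\sqrt\kappa B_t|\lesssim\eps^c\qquad\text{with probability }1-O(\eps^c).
\end{equation}

Let $(\tilde W,\tilde V)$ solve \eqref{eq:sde} with this $B$ and with $x=\phi(b)$. Let $e_0$ be the supremum in \eqref{eq:NB}. By \eqref{eq:N}, the quantity $Y=\frac{\kappa-4}2(V-\tilde V)$ differs from $\theta-\tilde\theta$ by at most $e_0$.
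\begin{itemize}
\item If $Y>e_0+\eps$, then $\theta>\tilde\theta+\eps$. There is no jump, and $dV=2\,dt/\theta\le d\tilde V$.
\item If $Y<-e_0$, then $\theta<\tilde\theta$, and $dV\ge2\,dt/\theta\ge d\tilde V$.
\end{itemize}
The jumps of $V$ are smaller than $\eps$, so $|Y|\le e_0+C\eps$ at all times. By \eqref{eq:N} again,
\begin{equation}\label{eq:WW}
\sup_{t\le\mathfrak t}|W_t-\tilde W_t|\lesssim\eps^c\qquad\text{with probability }1-O(\eps^c).
\end{equation}
The probability that $|\tilde W|$ reaches $L/2$ before time $L$ is at most $C/L$. So $\mathfrak t\ge L$, except on an event of probability $C/L+O(\eps^c)$.

\subsection{The curves}

Write $f_t(z)=g_t^{-1}(W_t+z)$, and define $\tilde f_t$ in the same way. Let $\tilde{\mathfrak t}$ be the first time at which $t\ge2L^2$ or $|\tilde W_t|\ge2L$. On the event \eqref{eq:WW}, we have $\mathfrak t\le\tilde{\mathfrak t}$.

\begin{lemma}\label{lem:deriv}
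There is $c>0$ such that, for $y\in(0,1)$, with probability $1-O(y^c)$, we have $y|\tilde f_t'(iy)|\le y^c$ and $|\tilde\eta(t)-\tilde f_t(iy)|\le Cy^c$ for all $t\le\tilde{\mathfrak t}$.
\end{lemma}

\begin{proof}
Let $p=(\kappa-4)/2$ and $Z_t=\tilde g_t(z)-\tilde W_t$. The process
\[
M_t(z)=|\tilde g_t'(z)|^{p(p+2\kappa-8)/(8\kappa)}\,(\Im Z_t)^{p^2/(8\kappa)}\,|Z_t|^{-p/\kappa}\,|Z_t-\tilde\theta_t|^{p(6-\kappa)/(2\kappa)}
\]
is a positive local martingale until $z$ is swallowed. The last factor is omitted if $x=\infty$. Indeed, $M$ is a ratio of two of the martingales of \cite{SW}, so its drift vanishes when $\tilde\theta>0$. It is a smooth function of semimartingales with absolutely continuous drifts, and $\tilde\theta>0$ for almost every $t$.

Suppose that $y|\tilde f_t'(iy)|\ge\rho$ for some $t\le\tilde{\mathfrak t}$. By Koebe's theorem, there is a point $z$ in a fixed grid of mesh $c\rho$ with $|z|\lesssim1$, $\Im z\ge c\rho$ and $|Z_t-iy|\le y/2$. At this point $|\tilde g_t'(z)|\gtrsim y$. Also $|Z_t-\tilde\theta_t|\gtrsim y(1+x)$ when $x<\infty$. Adding the exponents of $y$, we get
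\[
M_t(z)/M_0(z)\gtrsim\rho\,y^{p(p-\kappa+4)/(4\kappa)}=\rho\,y^{-(\kappa-4)^2/(16\kappa)}.
\]
By the maximal inequality and a union bound over the grid, this has probability $O(\rho^{-3}y^{(\kappa-4)^2/(16\kappa)})$. Take $\rho=y^c$ with $c$ small. Apply the bound at all heights $2^{-k}y$, and integrate $|\tilde f_t'|$ along the vertical segment.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Take $y=\eps^{c/2}$, with $c$ as in \eqref{eq:WW}. By Gr\"onwall's lemma for the reverse Loewner flow (see \cite{V}), $|f_t(z)-\tilde f_t(z)|\lesssim\eps^c/y=y$ whenever $\Im z\ge y/2$ and $t\le\mathfrak t$. Lemma~\ref{lem:deriv} and Cauchy's estimate then give $y|f_t'(iy)|\lesssim y^{c'}$ for some $c'>0$.

By Beurling's estimate, there is a crosscut of $\HH\setminus\eta[0,t]$ through $f_t(iy)$, of diameter at most $Cy|f'_t(iy)|$, that separates $\eta(t)$ from $\infty$. Lemma~\ref{lem:tip}, applied after rescaling by $CL$, shows that $\eta(t)$ is polynomially close to $f_t(iy)$. So, for some $c''>0$,
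\[
\sup_{t\le\mathfrak t}|\eta(t)-\tilde\eta(t)|\lesssim\eps^{c''}\qquad\text{with probability }1-O(\eps^{c''}).
\]
Choose $L$ to be a power of $1/\eps$ so small that the hidden factors $L^C$ are harmless. This proves both estimates of the theorem up to time $L$.

By time $L$, the curve $\eta$ has reached distance $c\sqrt L$ from the origin. By Condition C2, it later returns to distance $L^{1/4}$ with probability at most $CL^{-c}$. The same bound holds for $\tilde\eta$, because we have just shown that it is a locally uniform limit of exploration paths. After time $L$, both curves are then within spherical distance $CL^{-1/4}$ of $\infty$. This completes the proof.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:jordan} is the only place where conformal invariance enters. For $q=2$, our results therefore do not depend on \cite{O1}. For the other values of $q$ they do, and only through that statement.

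Two questions are left open. First, we have not determined the best exponent $\alpha$, and our proof gives only a small one. Second, the method stops short of $q=4$: the gap in \eqref{eq:gap} closes as $\kappa\downarrow4$, and Theorem~\ref{thm:rsw} is not available there. We do not know whether the interface converges at a polynomial rate in that case.

\end{document}
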